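\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Pf}{\operatorname{Pf}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}

\title[]{The low temperature scaling limit of the frustrated Ising model on the anisotropic triangular lattice and Painlev\'e III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ising antiferromagnet on the triangular lattice is critical at zero temperature. We determine the scaling limit of all of its spin correlations as this point is approached, for spins in arbitrary positions and for any anisotropy in the fully frustrated range. The $n$-spin correlation is a Pfaffian built from the isomonodromic data of Sato, Miwa and Jimbo, modulated by the ordering wave vector. The error estimate is uniform in the temperature and in the positions. In particular the two-point scaling function is the product of the two Painlev\'e III scaling functions of the ferromagnet, and this gives the exact amplitude of the divergence of the staggered susceptibility.
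\end{abstract}

\maketitle

The subject of this study is the Ising antiferromagnet on the triangular lattice, which frustration keeps disordered at every $T>0$ and leaves critical at $T=0$ \cite{Wan,Ste3}. In Theorem \ref{main} we establish for this critical point the counterpart of the scaling theory that Wu, McCoy, Tracy and Barouch \cite{WMTB} and Sato, Miwa and Jimbo \cite{SMJ} created for the ferromagnet. Witte \cite{Wit} identified the correlations along a lattice axis with a $\tau$-function of a Garnier system. He left aside the cases in which its singularities coalesce, and drew attention to the lack of accurate results for the antiferromagnet at $T>0$. The limit taken here is one of these coalescences, but we are not confined to an axis or to two spins.

The two-point scaling functions of the ferromagnet, below and above $T_C$, are \cite{WMTB}
\begin{equation}\label{Fpm}
 F_-(r)=\cosh\tfrac12\psi(r)\,\exp\Big(\tfrac14\int_r^\infty\big(\sinh^2\psi-\psi'^2\big)\,t\,dt\Big),\qquad F_+(r)=F_-(r)\tanh\tfrac12\psi(r),
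\end{equation}
where $\psi$ is the Painlev\'e III transcendent with $\psi''+\psi'/r=\frac12\sinh2\psi$ and $\psi\sim\frac2\pi K_0(r)$ as $r\to\infty$. Tracy \cite{Tra} proved that
\begin{equation}\label{Tracy}
 F_\pm(r)\sim 2^{-1/6}e^{3\zeta'(-1)}r^{-1/4},\qquad r\to0 .
\end{equation}

We also need the $n$-point theory. Number distinct points $z_1,\dots,z_n\in\mathbb C$ from top to bottom, and from right to left at equal heights. Let $d$ be their minimal distance. Cut the plane along the horizontal ray to the left of each point, and consider square integrable solutions of the Dirac equation
\begin{equation}\label{Dirac}
 2\bar\partial W=m\overline W,\qquad m>0,
\end{equation}
which change sign across each cut. Such a solution decays exponentially at infinity, and near $z_k$
\begin{equation}\label{expand}
 W=A_k(z-z_k)^{-1/2}+B_k(z-z_k)^{1/2}+m\overline{A_k(z-z_k)^{1/2}}+O(|z-z_k|^{3/2})
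\end{equation}
with principal branches. If $z_k$ lies on another cut, \eqref{expand} refers to the values below that cut, continued across it. We use the following results of \cite{SMJ}; see also \cite{Pal}, and \cite{Par} for the formulation by one real-linear equation.
\begin{enumerate}
\item[(a)] For each $l$ there is a unique solution $W_l$ with $\Im A_k=\delta_{kl}$. The matrix $\rho$ defined by $A_k(W_l)=i\delta_{kl}+\rho_{kl}$ is antisymmetric.
\item[(b)] Write $B_l(W_l)=i\cA_l$. Then $\frac12\Re\sum_l\cA_l\,dz_l=d\log\tau$ for a positive function $\tau$ which tends to $1$ as $d\to\infty$. Both $\tau$ and $\rho$ are functions of $mz=(mz_1,\dots,mz_n)$.
\item[(c)] For $n=2$ one has $\tau=F_-(r)$ and $\tau\rho_{12}=F_+(r)$, where $r=m|z_1-z_2|$.
\end{enumerate}
The functions $\tau$ and $\tau\Pf\rho$ are the scaling limits of the $n$-spin correlations of the ferromagnet below and above $T_C$ \cite{PT,Pal}.

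Now give the triangular lattice the couplings $K_1,K_2,K_3<0$ along its three axes, with Boltzmann weight $\exp\sum K_j\sigma\sigma'$. We call the model fully frustrated when the numbers $a_j=e^{2K_j}$ are the sides of a triangle, that is
\begin{equation}\label{param}
 a_j=\tfrac12m\sin\gamma_j,\qquad \gamma_j>0,\quad\gamma_1+\gamma_2+\gamma_3=\pi .
\end{equation}
Zero temperature is the limit $m\to0$, and the isotropic model has $\gamma_j=\pi/3$. Draw the lattice with triangles of this same shape, the bonds with coupling $K_j$ being the vectors
\[
 e_1=e^{i\gamma_2}\sin\gamma_1,\qquad e_2=-e^{-i\gamma_1}\sin\gamma_2,\qquad e_3=e_1-e_2=\sin\gamma_3 .
\]
The ordering wave vector $Q$ is defined by $Q\cdot e_1=\pi-\gamma_1$ and $Q\cdot e_2=\gamma_2-\pi$. As usual the thermodynamic limit is taken through periodic lattices, and odd correlations vanish.

\begin{theorem}\label{main}
Fix an even $n\ge2$, an exponent $N\ge0$ and $\gamma_*>0$. There are $m_0,d_0>0$ such that, if $0<m\le m_0$, all $\gamma_j\ge\gamma_*$, and the sites $x_1,\dots,x_n$ are numbered as above and have minimal distance $d\ge d_0$, then
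\begin{equation}\label{result}
 \langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle=(4m)^{n/4}\,\tau(mx)^2\Big\{\Pf\big[\rho_{kl}(mx)\cos Q\cdot(x_k-x_l)\big]+O\big(d^{-1/2}(1+md)^{-N}\big)\Big\}.
\end{equation}
The implied constant depends only on $n$, $N$ and $\gamma_*$.
\end{theorem}

No relation between $m$ and the separations is assumed, and the separations need not be comparable with each other. So one formula covers the scaling regime, in which $mx$ is fixed, and the whole crossover to the ground state. Apart from $Q$ and the shape of the lattice, nothing in it depends on the anisotropy. For two spins the scaling function is $F_+F_-$; see Corollaries \ref{twopoint} and \ref{suscept}.

The earlier exact results on the decay of these correlations concern the lattice axes. Stephenson \cite{Ste1,Ste3,Ste4} wrote the two-point function there as a Toeplitz determinant. He found its exponential decay at fixed $T>0$, and at $T=0$ the law $0.632226\,R^{-1/2}\cos(2\pi R/3)$ for the isotropic model, which is an instance of the theorem of \cite{DIK}. Between these regimes two pairs of singularities of the symbol collide on the unit circle; the collision of a single pair was analysed in \cite{CIK}. For the crossover, and for directions off the axes, Jacobsen and Fogedby \cite{JF} and Wojtas and Millane \cite{WM} relied on simulations and approximate formulae. That two Ising models should appear is an old expectation. It is suggested by the Coulomb gas picture \cite{NHB}, by the relation to the XY chain \cite{Pes}, and by the exact factorisation of the fully frustrated square lattice \cite{For,PA}. We know of no such factorisation for the triangular lattice, and of no earlier proof of a scaling limit there. At $T=0$ the spins are exponentials of a dimer height function, and correlations of that type were studied by Dub\'edat \cite{Dub}. At $T>0$ the height function is destroyed by vortices.

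The plan of the proof is borrowed from Chelkak, Hongler and Izyurov \cite{CHI} and from its massive versions \cite{Par,CIM}. One reads a logarithmic derivative off a branching fermion correlation \cite{KC} and compares this with a continuum boundary value problem. Those works treat ferromagnets, and their a priori estimates and normalisations depend on this. Here the lattice equation has two Dirac points $\pm Q$, and the spin correlation oscillates in sign. We therefore work with the disorder correlation, which is positive, and control the fermions by an exact sum of squares identity (Lemma \ref{coercive}). This identity is the source of the uniformity in Theorem \ref{main}.

Throughout, $m$ is small, $d$ is large, and $\ell=\min(d,1/m)$. Constants depend only on $n,N,\gamma_*$, and an estimate containing $N$ holds for every $N$.

\subsection{Spinors of the massive Dirac equation}

With one branch point at the origin, the solution in (a) is $W_0=ie^{-m|z|}z^{-1/2}$. For two solutions of \eqref{Dirac} the function $\bar\partial(WW')=m\Re(W\overline{W'})$ is real. Hence
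\[
 [W,W']=\Im\frac1{2\pi i}\oint WW'\,dz
\]
is unchanged by deformations of the contour. We take the contour around one branch point.

\begin{lemma}\label{cont}
Let $r$ be the distance from $z$ to the nearest $z_k$, and let $j=0,1,2$. Then $\|\rho\|\le1$ and
\begin{gather}
 |\nabla^jW_l|\le Cr^{-1/2-j}e^{-cmr},\label{Wbound}\\
 \big|\nabla^j\big(W_l-A_ke^{-mr}(z-z_k)^{-1/2}\big)\big|\le C\ell^{-1}r^{1/2-j}\qquad\text{if } r=|z-z_k|\le\ell/2 .\label{Wreg}
\end{gather}
Furthermore
\begin{equation}\label{pairs}
 [W_l,W_0(\cdot-z_k)]=\rho_{kl},\qquad [W_l,-\partial_yW_0(\cdot-z_l)]=-\tfrac12\Re\cA_l,\qquad |\rho_{kl}|+d\,|\Re\cA_l|\le Ce^{-cmd}.
\end{equation}
\end{lemma}

\begin{proof}
As distributions, $\bar\partial W^2=m|W|^2+\pi\sum_kA_k^2\delta_{z_k}$. Integrating this for $W=\sum\xi_lW_l$ with real $\xi$ gives $m\int|W|^2=\pi(|\xi|^2-|\rho\xi|^2)$. So $\|\rho\|\le1$, and $W_l^2$ is the Cauchy transform of a measure of bounded total variation. The integral of $|W_l|^2$ over any disc of radius $r$ is therefore $O(r)$. Off the branch points $\Delta W=m^2W$, so $\Delta|W|^2\ge2m^2|W|^2$. The mean value inequality for this operator gives \eqref{Wbound} for $j=0$, and interior regularity gives it for $j=1,2$.

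For \eqref{Wreg} rescale to $\ell=1$, so that $m\le1$, and separate variables about $z_k$. By \eqref{expand} the only unbounded mode is $A_k(z-z_k)^{-1/2}\cosh mr$. By \eqref{Wbound} the other modes sum to $O(r^{1/2})$, with the corresponding bounds on derivatives. Replacing $\cosh mr$ by $e^{-mr}$ makes an error of the same size.

The two identities in \eqref{pairs} follow by shrinking the contour. For the second, note that $[W_0,\partial_yW_0]=0$, as one sees by expanding the contour. Also $W_l-W_0(\cdot-z_l)=i\cA_l(z-z_l)^{1/2}+O(r^{3/2})$ and $-\partial_yW_0=-\frac12z^{-3/2}+O(|z|^{-1/2})$. The bounds follow from \eqref{Wbound} on a contour of radius $d/2$.
\end{proof}

It is convenient to complexify \eqref{Dirac} to $Dw=0$, where
\[
 Dw=(2\bar\partial w_2-mw_1,\;2\partial w_1-mw_2).
\]
The functions $w^l=(\overline{W_l},W_l)$, $l=0,\dots,n$, are solutions.

\subsection{Fermions on the triangular lattice}

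The rows are the lattice lines parallel to $e_3$. Consider first a parallelogram with free boundary. Let $Z_x$ multiply by the spin at $x$ and let $X_x$ reverse it. Put $H=\exp(K_3\sum Z_{x-e_3}Z_x)$, and let $U$ be the matrix of the Boltzmann weights between two rows. The transfer matrix is $V=H^{1/2}UH^{1/2}$. Operators are inserted between consecutive factors $V$, with higher rows to the left, and brackets are normalised by the partition function. On each row define
\[
 \mu_x=\prod_{y<x}X_y,\qquad \alpha_x=Z_x\mu_x,\qquad\beta_x=Z_{x-e_3}\mu_x,\qquad c_{1}=\tfrac12(\alpha+\beta),\quad c_2=\tfrac12(\alpha-\beta).
\]
Distinct fermions $\alpha,\beta$ anticommute, and $\alpha^2=-\beta^2=1$. The fermions at $x$ commute with $\mu_y$ if $x>y$ and anticommute with it if $x<y$. With $\mu_x$ itself, $\alpha_x$ commutes and $\beta_x$ anticommutes. Moreover
\begin{equation}\label{algebra}
 Z_x=\alpha_x\mu_x,\qquad\mu_{x+e_3}=-\beta_{x+e_3}\alpha_x\mu_x,\qquad H^{1/2}c_{1,2}H^{-1/2}=a_3^{\pm1/2}c_{1,2}.
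\end{equation}

Let $p$ be a triangle in the strip between two rows. Let $\nu_p$ be the product of $e^{-2K\sigma\sigma'}$ over the slanted bonds of the strip to the left of $p$. Multiply $\nu_p$ by the spin at the right end of the base, at the left end of the base, or at the apex, and call the results $b_p^+$, $b_p^-$ and $o_p$. Since $e^{-2K\sigma\sigma'}=\cosh2K-\sigma\sigma'\sinh2K$, the variable $o_p$ equals both
\begin{equation}\label{apex}
 o^R_p=\frac{b^-_{p'}+b^+_p\sinh2K_R}{\cosh2K_R}\qquad\text{and}\qquad o^L_p=\frac{b^+_{p''}-b^-_p\sinh2K_L}{\cosh2K_L}.
\end{equation}
Here $p',p''$ are the right and left neighbours of $p$, and $K_R,K_L$ are the couplings on its right and left sides.

Label $p$ by the right end $x$ of its base. If $p$ points up then $b_p^\pm$ is the operator $U(c_2\pm c_1)$ at $x$, and if $p$ points down it is $(c_1\pm c_2)U$. Multiplying by $H^{1/2}$ on both sides turns these into $a_3^{1/2}V(c_2\pm c_1/a_3)$ and $a_3^{1/2}(c_1\pm c_2/a_3)V$. This motivates the following definition.

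\begin{definition}
Let $\phi$ assign to each site two vectors $\phi^\up,\phi^\dn\in\mathbb R^2$, used in the strips above and below the site. Put $b^\pm_p=\frac12(\phi_2^\up\pm\phi^\up_1/a_3)$ and $\varepsilon_p=1$ if $p$ points up. Put $b_p^\pm=\frac12(\phi^\dn_1\pm\phi^\dn_2/a_3)$ and $\varepsilon_p=-1$ if $p$ points down. With \eqref{apex} and $\Lambda=(1+a_1^2)(1+a_2^2)$ set
\[
 E_p\phi=\Lambda(o_p^L-o_p^R),\qquad L_p\phi=-a_3\Lambda^{-1}(o_p^L+o_p^R).
\]
We regard $E\phi$ and $L\phi$ as two-component functions of the site, the up triangle coming first.
\end{definition}

Let $T_j$ be the shift by $e_j$, and put $\tilde a_1=a_1(1+a_2^2)$, $\tilde a_2=a_2(1+a_1^2)$. Substitution shows that $L$ differs from the identity by a local operator with coefficients $O(m)$, and that
\begin{equation}\label{Eop}
 E=\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf B^*&-\mathsf A^*\end{pmatrix},\qquad
 \mathsf A=\frac{a_1^2-a_2^2}{a_3}-\tilde a_2T_1+\tilde a_1T_2,\qquad
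 \mathsf B=1-a_1^2a_2^2+\frac{\tilde a_2T_1+\tilde a_1T_2}{a_3}.
\end{equation}
We record three consequences.

First, when $\phi^\up=\phi^\dn$ the operator $E^*E$ is the scalar $P=|\mathsf A|^2+|\mathsf B|^2$. Expanding,
\begin{equation}\label{Pop}
 \frac{a_3^2}{\Lambda}P=|\hat a_3+\hat a_2T_1+\hat a_1T_2|^2+\Gamma,\qquad
 \hat a_i^2=a_i^2\frac{(1-a_j^2)(1-a_k^2)}{1-a_i^2},\qquad \Gamma=a_1^2a_2^2a_3^2+\sum_i(a_i^2-\hat a_i^2),
\end{equation}
where $\{i,j,k\}=\{1,2,3\}$. Up to $O(m^6)$, $\Gamma$ equals $2\sum_{j<k} a_j^2a_k^2-\sum a_i^4$, which is of exact order $m^4$ by Heron's formula. In the isotropic case $\Gamma=3a^4+a^6$. So our parameters can be joined to $K=0$ by a path along which $P>0$ on the unit torus.

Secondly, for a $\mathbb C^2$-valued function $w$ let $\cS w(x)=2\Re\big(e^{iQ\cdot x}w(x)\big)$. On a cut we take the two boundary values, and within distance $2$ of a branch point we put $\cS w=0$. Let $h=\sin\gamma_1\sin\gamma_2$ be the height of a strip. We have $e^{iQ\cdot e_1}\sin\gamma_2=e_2$ and $e^{iQ\cdot e_2}\sin\gamma_1=-e_1$. So to leading order $\mathsf B$ acts on the amplitude $w$ as $2ih\bar\partial$, and $\mathsf A$ acts as $-ihm$. Away from the branch points Taylor's formula gives
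\begin{equation}\label{Taylor}
 E\cS w=\cS(ihDw)+O\big(|\nabla^2w|+m|\nabla w|+m^2|w|\big),
\end{equation}
the error being a supremum over the triangle of sites involved.

Thirdly, \eqref{apex} gives $(o_p^R)^2+(o^L_{p'})^2=(b_{p'}^-)^2+(b_p^+)^2$. Multiply by $\varepsilon_p=-\varepsilon_{p'}$, sum over $p$ and polarise. For square summable $\phi,\phi'$ we obtain Green's formula
\begin{equation}\label{Green}
 \Omega(\phi,\phi'):=\sum_x\big[\phi_1\phi_2'+\phi_2\phi_1'\big]^\up_\dn=\sum_p\varepsilon_p\big(E_p\phi\,L_p\phi'+L_p\phi\,E_p\phi'\big).
\end{equation}

About the thermodynamic limit we use one standard consequence of the Pfaffian solution \cite{Ste1,MW}. As long as $P>0$ on the torus along a path from $K=0$, local expectations are polynomials in Fourier coefficients of rational functions with denominator $P$. They are therefore analytic in the couplings along the path.

\begin{lemma}\label{Wick}
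Let $n\ge0$ be even and $M=\langle\mu_{x_1}\cdots\mu_{x_n}\rangle$. In the thermodynamic limit $M>0$, and insertions of fermions into this bracket, divided by $M$, obey Wick's theorem. The bracket with two fermions decays exponentially as one of them is moved to infinity.
\end{lemma}

\begin{proof}
These brackets contain an even number of strings. Reversing the spins between two strings replaces them by a finite path, so each bracket is the expectation of a local observable. For $M$ this observable is positive.

In the parallelogram, $V$ and $\mu_x$ are products of exponentials of fermion bilinears, and the free boundary is a Fock vacuum. So Wick's theorem holds there \cite{Pal}. For small couplings the Gibbs state is unique, so the theorem passes to the limit. It is a polynomial identity between local expectations, so it extends by analyticity.

Let $\phi_j(x)$ be the bracket containing $c_j(x)$ and one fixed fermion. Since $n$ is even, after changes of sign it satisfies $E\phi=0$ and $\phi^\up=\phi^\dn$ outside a finite set. For small couplings $\phi$ decays, by the high temperature expansion. Thus $\phi^\up=E^*P^{-1}f$, where $f=E\phi^\up$ has a fixed finite support. This identity also extends by analyticity, and its right side decays exponentially.
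\end{proof}

\begin{definition}
Mark the sites $x_1,\dots,x_n$ and cut the plane as before. A \emph{lattice spinor} is a square summable $\phi$ with $\phi^\up=\pm\phi^\dn$ at every unmarked site, the sign being minus on an odd number of cuts. Near $x_k$ we remove the other cuts by a change of sign, as in \eqref{expand}. Write $\alpha=\phi_1+\phi_2$ and $\beta=\phi_1-\phi_2$, and write the four values at $x_k$ as
\[
 \alpha^{\up,\dn}=r_1\pm s_1,\qquad\beta^{\up,\dn}=s_2\pm r_2 .
\]
The \emph{source} at $x_k$ is $S_k=s_1+e^{i\gamma_3}s_2$, and the \emph{response} is $R_k=r_2+e^{i\gamma_3}r_1$.
\end{definition}

Since $\phi_1\phi_2'+\phi_2\phi_1'=\frac12(\alpha\alpha'-\beta\beta')$, for two lattice spinors we have
\begin{equation}\label{OmegaSR}
 \Omega(\phi,\phi')=e_3^{-1}\Im\sum_k\big(R_k\overline{S_k'}+R_k'\overline{S_k}\big).
\end{equation}

The spinors we need arise as follows. In $M$ replace $\mu_{x_l}$ by $\eta\mu_{x_l}$, where $\eta$ is $\alpha_{x_l}$ or $\beta_{x_l}$. Insert $c_j(x)$ above or below all the other operators of its row, attach a minus sign if it stands to the right of $\eta$, and divide by $M$. This defines $\phi_j^\up(x)$ and $\phi_j^\dn(x)$. By \eqref{apex} we have $E\phi=0$. By the commutation rules and Lemma \ref{Wick}, $\phi$ is a lattice spinor with $S_k=0$ for $k\ne l$. Its source $S_l$ is $1$ if $\eta=\alpha_{x_l}$ and $-e^{i\gamma_3}$ if $\eta=\beta_{x_l}$. Up to sign, every contraction of two distinct fermions at marked sites is one of the numbers $r_1,r_2$ of these spinors.

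Let $\phi^l$ be the spinor with $\eta=\alpha_{x_l}$. Then \eqref{algebra} and Wick's theorem give the exact relations
\begin{equation}\label{exact}
 \langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle=M\,\Pf\big[r_1(\phi^l;x_k)\big]_{k<l},\qquad
 \frac{M(\dots,x_l+e_3,\dots)}{M(\dots,x_l,\dots)}=-\beta(\phi^l;x_l+e_3).
\end{equation}

\subsection{Lattice spinors with a single branch point}

Look for solutions of $E\phi=0$ on which $T_1T_2^{-1}$ acts as $\zeta$, with $|\zeta|=1$, and $T_2$ acts as $\lambda$. Since $\det E=-P$, there is one root with $|\lambda|<1$ and one with $|\lambda|>1$. The two rows of \eqref{Eop} are linear in $\lambda$ and in $1/\lambda$ respectively. Eliminating $\lambda$ gives $\alpha^2\Pi_+^2=\beta^2\zeta^2\Pi_-^2$, where
\[
 \Pi_\pm=(1+ve^{i\gamma}\zeta^{\pm1})^{1/2}(1+ve^{-i\gamma}\zeta^{\pm1})^{1/2},\qquad v=\frac{1-a_3}{1+a_3},\qquad
 \cos\gamma=\frac{a_1^2+a_2^2-a_3^2-a_1^2a_2^2a_3^2}{2a_1a_2(1-a_3^2)}.
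\]
Note that $v=1-me_3+O(m^2)$ and $\gamma=\gamma_3+O(m^2)$. The four zeros of $\Pi_\pm^2$ are the singularities of the Garnier system in \cite{Wit}.

When $a_1=a_2$ and $\zeta=-1$, the mode decaying upwards has $\lambda=0$ and $\phi_2=0$. By continuity this fixes the sign of $\alpha/\beta$ for all parameters. The symmetry $\phi(x)\mapsto(\phi_2,-\phi_1)(-x)$ then gives the mode decaying downwards. So, with $\hat\phi=\sum_j\phi(je_3)\zeta^{-j}$, data on the row through $0$ extend to a decaying solution in the upper or lower half-plane exactly when
\begin{equation}\label{modes}
 \hat\alpha^\up=-\zeta\frac{\Pi_-}{\Pi_+}\hat\beta^\up,\qquad\text{respectively}\qquad\hat\alpha^\dn=\zeta\frac{\Pi_-}{\Pi_+}\hat\beta^\dn .
\end{equation}

For $S=s_1+e^{i\gamma_3}s_2$ we define solutions $g[S]$ and $g^\sharp$ by
\begin{align*}
 g[S]:&\quad\hat\alpha^\up=-\hat\alpha^\dn=\frac{s_1-s_2\zeta}{\Pi_+},\qquad\hat\beta^\up=\hat\beta^\dn=\frac{s_2-s_1/\zeta}{\Pi_-},\\
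 g^\sharp:&\quad\hat\alpha^\up=\hat\alpha^\dn=\Pi_-,\qquad\hat\beta^\up=-\hat\beta^\dn=-\Pi_+/\zeta .
\end{align*}
For $g[S]$, the function $\alpha$ is supported on $j\le0$ and $\beta$ on $j\ge0$. So $g[S]$ is a lattice spinor branched at $0$, with source $S$ and response zero. For $g^\sharp$, the function $\alpha$ is supported on $j\ge0$ with $\alpha(0)=1$, and $\beta$ is supported on $j\le1$ with $\beta^\up(e_3)=-1$. From now on $\delta$ is one plus the distance to the nearest marked site.

\begin{lemma}\label{asym}
Let $\kappa=(8\pi)^{-1/2}e^{i(\pi/4-\gamma_3/2)}$. Then
\[
 |g[S]-\cS(\kappa Sw^0)|\le C|S|\delta^{-3/2}(1+m\delta)^{-N},\qquad
 |g^\sharp+\cS(2e_3^2\kappa\,\partial_yw^0)|\le C\delta^{-5/2}(1+m\delta)^{-N}.
\]
\end{lemma}

\begin{proof}
The two half-planes are treated alike, so let $x=je_3+te_2$ with $t\ge0$. The solution at $x$ is the mean of $\hat\phi^\up\zeta^j\lambda^t$ over the unit circle. At $m=0$ the symbol $P$ vanishes on the torus only at $\pm Q$. Outside fixed neighbourhoods of $\zeta=-e^{\pm i\gamma_3}$, therefore, $\hat\phi^\up$ and $\lambda$ are uniformly smooth and $|\lambda|\le1-c$. With a smooth cut-off this part contributes $O(\delta^{-N})$.

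The two neighbourhoods give complex conjugate contributions. In the first put $\zeta=-e^{i\gamma_3+iqe_3}$ and $\varkappa=(q^2+m^2)^{1/2}$, so that the measure is $e_3\,dq/2\pi$. By \eqref{Taylor}, $P=h^2(|k|^2+m^2)$ at the wave vector $Q+k$, up to cubic terms. Hence
\begin{gather*}
 \Pi_\pm=\sqrt2\,e_3\,e^{\mp i(\pi/4-\gamma_3/2)}(m\mp iq)^{1/2}\big(1+O(\varkappa)\big),\\
 \zeta^j\lambda^t=\exp\big(iQ\cdot x+iq\Re x-(\varkappa+O(\varkappa^2))\Im x\big).
\end{gather*}
These estimates hold for complex $q$ within $c\varkappa$ of the real axis, so they may be differentiated.

On the upper side of the real axis, $w^0_1+w^0_2$ and $w^0_1-w^0_2$ have the Fourier transforms
\[
 2\sqrt\pi(m-iq)^{-1/2}\qquad\text{and}\qquad-2i\sqrt\pi(m+iq)^{-1/2}.
\]
They extend upwards with the factor $e^{-\varkappa y}$. So without the error terms we get exactly the Fourier integrands of $\kappa Sw^0$ and $-2e_3^2\kappa\partial_yw^0$, which have size $\varkappa^{-1/2}$ and $\varkappa^{1/2}$. The error terms bring one more factor $\varkappa$. On a dyadic range of $\varkappa$, the factor $e^{-c\varkappa\Im x}$ and repeated integration by parts bound their contribution by $C\varkappa^{2\mp1/2}(1+\varkappa\delta)^{-N}$. The same bound holds for the continuum integrals over $|q|\ge c$. Summing over dyadic $\varkappa\ge m$ proves the lemma.
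\end{proof}

We also need local spinors with a prescribed response, and for these approximate solutions suffice. Put $\phi^\flat=(\phi_1,-\phi_2)$. This exchanges $\alpha$ and $\beta$, so $g[R]^\flat$ has source zero and response $R$. For $g=g[R]$, \eqref{Eop} gives $Eg^\flat=2(\mathsf Ag_1,\mathsf A^*g_2)$. In the same way $Dw^{0\flat}=2m(-w^0_1,w^0_2)$.

Let $z_k$ be any point of the segment $[x_k,x_k+e_3]$; this freedom is used in the proof of Theorem \ref{main}. Put $\kappa_k=\kappa e^{-iQ\cdot x_k}$ and
\[
 g_k=\big(g[S_k]+g[R_k]^\flat\big)(\cdot-x_k),\qquad u_k=\kappa_k\big(S_kw^0+R_kw^{0\flat}\big)(\cdot-z_k).
\]
A bounded displacement of the centre of $w^0$ is within the errors of Lemma \ref{asym}. So for $|S_k|+|R_k|\le1$ we have
\begin{equation}\label{local}
 g_k=\cS u_k+O(\delta^{-3/2}),\qquad Eg_k=\cS(ihDu_k)+O(m\delta^{-3/2})=O(m\delta^{-1/2}).
\end{equation}

\subsection{Comparison of the lattice and continuum spinors}

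Let $\chi_k$ be a smooth cut-off on the scale $\ell$, equal to $1$ within $\ell/16$ of $x_k$ and to $0$ beyond $\ell/8$. Norms are $\ell^2$ norms, and we use the weight $\varpi=\ell(1+\delta/\ell)^{5/4}$.

\begin{lemma}\label{coercive}
Every lattice spinor satisfies $\|\phi/\varpi\|\le C\|E\phi\|+C\ell^{-1/2}(|S|+|R|)$.
\end{lemma}

\begin{proof}
By \eqref{local} and $m\le1/\ell$, both $\|\chi_kg_k/\varpi\|$ and $\|E(\chi_kg_k)\|$ are $O(\ell^{-1/2}(|S|+|R|))$. Subtracting $\sum\chi_kg_k$, we may assume that $\phi$ vanishes at the marked sites.

Each $E_p\phi$ involves three mutually adjacent sites. So $\|E\phi\|^2$ is a sum of terms attached to sites and to bonds. A product of two values of $\phi$, at one site or at the ends of a horizontal bond, is the same above and below the row. The only possible exception is a product involving a marked site, and that is zero. Hence the cancellations in $E^*E=P$ are unaffected by the cuts, and \eqref{Pop} gives
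\begin{equation}\label{SOS}
 \frac{a_3^2}{\Lambda}\|E\phi\|^2=\frac12\sum_t\Big|\sum_{j=1}^3\hat a_j\phi(t_j)\Big|^2+\Gamma\|\phi\|^2 .
\end{equation}
Here $t$ runs over all triangles, and $t_j$ is the vertex opposite the side parallel to $e_j$. Since $\hat a_j=a_j(1+O(m^2))$ and $\Gamma\ge cm^4$, it follows that
\[
 \sum_t\Big|\sum_j\sin\gamma_j\,\phi(t_j)\Big|^2\le C\|E\phi\|^2 .
\]

The inner sum vanishes exactly when $\phi$ has the form $\Re(\Phi e^{iQ\cdot x})$ on $t$, with $\Phi\in\mathbb C^2$. Attach to each bond the unique $\Phi$ which reproduces $\phi$ at its two ends. This is possible because $|\sin Q\cdot e_j|=\sin\gamma_j$. The amplitudes on the sides of $t$ then differ by at most a constant times the inner sum. Thus $\Phi$ is a function on the medial lattice which changes sign around each $x_k$ and satisfies
\[
 |\phi|\le C|\Phi|,\qquad\|\nabla\Phi\|\le C\|E\phi\|,
\]
where differences are taken with the signs of the cuts.

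On a circuit of length $O(\ell)$ around a single $x_k$, the change of sign gives $\sum|\Phi|^2\le C\ell^2\sum|\nabla\Phi|^2$. Summing over concentric circuits,
\[
 \ell^{-2}\sum_{\delta\le\ell/4}|\Phi|^2\le C\|\nabla\Phi\|^2 .
\]
Finally apply the ordinary Poincar\'e inequality to the single-valued function $|\Phi|$, on the discs of radius $2^j\ell$ about $x_k$. Its root mean square on the $j$th disc is $O((j+1)\|\nabla\Phi\|)$. Summing against $\varpi^{-2}$ over $j$ and $k$ gives $\|\Phi/\varpi\|\le C\|\nabla\Phi\|$.
\end{proof}

Form $W_l$, $\rho$ and $\cA_l$ with the branch points $z_k\in[x_k,x_k+e_3]$. Introduce the Hermitian matrix and the error size
\[
 \mathsf H_{kl}=i\rho_{kl}e^{iQ\cdot(x_k-x_l)},\qquad\epsilon=d^{-1/2}(1+md)^{-N}.
\]

\begin{proposition}\label{compare}
A lattice spinor with $E\phi=0$ and $|S|=1$ satisfies $R=\mathsf HS+O(\epsilon)$. Moreover
\[
 -\beta(\phi^l;x_l+e_3)=1+e_3\Re\cA_l+O(\epsilon/d).
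\]
\end{proposition}

\begin{proof}
\emph{An approximate solution.} Given $S$ with $|S|=1$, let $w=\sum_l\kappa_lS_lw^l$. Form $g_k$ and $u_k$ with the source $S_k$ and the response $(\mathsf HS)_k$. By (a), $u_k$ has the same singular terms as $w$ at $z_k$. So $w-u_k$ obeys the bound \eqref{Wreg}. Put
\[
 \tilde\phi[S]=\cS w+\sum_k\chi_k(g_k-\cS u_k).
\]
This is a lattice spinor with source $S$ and response $\mathsf HS$. We claim that
\begin{equation}\label{consist}
 |E\tilde\phi|\le C\delta^{-3/2}(\ell+\delta)^{-1},\qquad\text{and hence}\qquad\|E\tilde\phi\|\le C\ell^{-1},\quad\|\varpi E\tilde\phi\|\le C .
\end{equation}

Where all $\chi_k$ vanish, this follows from \eqref{Taylor}, \eqref{Wbound} and $Dw=0$. Where $\chi_k=1$ we have $\tilde\phi=g_k+\cS(w-u_k)$. By \eqref{local}, \eqref{Taylor} and \eqref{Wreg},
\[
 E\tilde\phi=\cS(ihDu_k)+\cS\big(ihD(w-u_k)\big)+O(\ell^{-1}\delta^{-3/2}),
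\]
and the first two terms cancel. At a bounded distance from $x_k$, where \eqref{Taylor} does not apply, $Eg_k$ and $\cS(w-u_k)$ are separately $O(\ell^{-1})$. In the transition zone the preceding two estimates both hold. The commutator of $E$ with $\chi_k$ then adds $O(\ell^{-1}|g_k-\cS u_k|)=O(\ell^{-5/2})$. This proves \eqref{consist}.

\emph{A first estimate.} Apply \eqref{Green} and \eqref{OmegaSR} to $\phi$ and $\tilde\phi[S']$, for an arbitrary unit vector $S'$. Since $\mathsf H$ is Hermitian, Lemma \ref{coercive} gives
\[
 \Big|\Im\sum_k(R-\mathsf HS)_k\overline{S'_k}\Big|\le C\|\phi/\varpi\|\,\|\varpi E\tilde\phi[S']\|\le C\ell^{-1/2}(1+|R|).
\]
As $\|\mathsf H\|\le1$ and $\ell$ is large, we conclude that $|R-\mathsf HS|\le C\ell^{-1/2}$. Lemma \ref{coercive}, applied to the difference, now yields
\begin{equation}\label{close}
 \|(\phi-\tilde\phi[S])/\varpi\|\le C\ell^{-1}.
\end{equation}

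\emph{The values at a branch point.} Let $\chi$ be a cut-off on the scale $d$, equal to $1$ within $d/4$ of $x_k$ and to $0$ beyond $d/2$. Let $G$ be $g[S']$ with $|S'|=1$, or $g^\sharp$, centred at $x_k$. Put $\nu=0$ in the first case and $\nu=1$ in the second. By Lemma \ref{asym}, $G$ is approximated by $\cS\big(\xi(\overline{W'},W')\big)$, where
\[
 (\xi,W')=\big(\kappa_kS',\,W_0(\cdot-z_k)\big)\qquad\text{or}\qquad(\xi,W')=\big(2e_3^2\kappa_k,\,-\partial_yW_0(\cdot-z_k)\big).
\]
By \eqref{Green}, $\Omega(\phi,\chi G)=\sum_p\varepsilon_pL_p\phi\,E_p(\chi G)$. The function $E(\chi G)$ is supported in the annulus where $\chi$ varies, and there it is $O(d^{-3/2-\nu}(1+md)^{-N})$. On this annulus $\tilde\phi=\cS w$. Since $d/\ell\le1+md$, replacing $\phi$ by $\cS w$ costs $O(\epsilon d^{-\nu})$, by \eqref{close}.

Now use \eqref{Taylor} and Lemma \ref{asym} for $E(\chi G)$, and replace $L$ by the identity. Discard the terms oscillating as $e^{\pm2iQ\cdot x}$ by a summation by parts, and replace the remaining sum by an integral. Each of these steps costs $O(d^{-1-\nu}(1+md)^{-N})$. There is one site per area $he_3$. Up to $O(\epsilon d^{-\nu})$ we therefore obtain
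\[
 \Omega(\phi,\chi G)=-\frac4{e_3}\sum_l\Re\big(\overline{\kappa_lS_l}\,\xi\big)\,\Im\int2(\bar\partial\chi)W_lW'\,dx\,dy
 =\frac{8\pi}{e_3}\sum_l\Re\big(\overline{\kappa_lS_l}\,\xi\big)\,[W_l,W'] .
\]
Recall that $8\pi|\kappa|^2=1$. For $G=g[S']$ the left side is $e_3^{-1}\Im(R_k\overline{S'})$, by \eqref{OmegaSR}. The right side is $e_3^{-1}\Im\big((\mathsf HS)_k\overline{S'}\big)$, by \eqref{pairs}. This proves the first assertion.

For the second take $\phi=\phi^l$, $k=l$ and $G=g^\sharp$. By \eqref{pairs} the right side is $-e_3\Re\cA_l$. On the left side only the sites $x_l$ and $x_l+e_3$ contribute. Their contributions are $s_1=1$ and $\beta(\phi^l;x_l+e_3)$.
\end{proof}

\subsection{Correlations of $n$ spins in arbitrary positions}

\begin{proof}[Proof of Theorem \ref{main}]
Take $z_k=x_k$ in Proposition \ref{compare}. Since $\Im R_k=e_3r_1$, the first relation in \eqref{exact} becomes
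\begin{equation}\label{step1}
 \langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle=Me_3^{-n/2}\Big\{\Pf\big[\rho_{kl}\cos Q\cdot(x_k-x_l)\big]+O(\epsilon)\Big\}.
\end{equation}

Next take the logarithm of the second relation in \eqref{exact}, use Proposition \ref{compare}, and average over $z_l\in[x_l,x_l+e_3]$. By (b) and \eqref{pairs}, the function $\log M-2\log\tau$ changes by $O(\epsilon/d)$ when one site moves one step to the right. Spread the configuration out by moving the $k$th site from the left $k$ steps to the right in each unit of time. At time $t$ the minimal distance is at least $c\max(d,t)$. The changes therefore sum to $O(\epsilon)$, and
\begin{equation}\label{step2}
 M=M_\infty\,\tau(mx)^2\big(1+O(\epsilon)\big),
\end{equation}
where $M_\infty$ is the limit of $M$ along this path. It remains to evaluate $M_\infty$, and for this the couplings are held fixed.

We first show that $M$ has a single limit as $d\to\infty$. Consider the disorder correlation $M^\triangle=\langle\nu_{p_1}\cdots\nu_{p_n}\rangle$ of $n$ triangles. It does not depend on the routes of the disorder lines, so it favours none of the three axes. For either triangle on the base $[x-e_3,x]$, the insertion $\nu_p$ is one of the operators
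\[
 H^{\mp1/2}\mu_xH^{\pm1/2}=(\cosh K_3\pm\alpha_x\beta_x\sinh K_3)\mu_x .
\]
All contractions between these fermions are responses, and these are $O(d^{-N})$ by Proposition \ref{compare} and \eqref{pairs}. Wick's theorem gives
\[
 M^\triangle=(\cosh K_3)^nM\big(1+O(d^{-N})\big).
\]
So $\log M^\triangle$ changes by $O(d^{-N})$ when one triangle is moved across a horizontal bond. Permuting the axes, the same holds for every bond.

It follows that $\log M^\triangle$ changes by $O(d^{1-N})$ along the whole spreading path. At a late time $t$ all the distances are of order $t$. Any two such configurations are joined by a path of length $O(t)$ along which $d\ge ct$. Hence $M^\triangle$, and with it $M$, has a limit as $d\to\infty$ which does not depend on the configurations.

To compute this limit, arrange the sites in horizontal pairs $x,x+Je_3$. By \eqref{algebra},
\[
 \mu_x\mu_{x+Je_3}=\prod_{j=0}^{J-1}\alpha_{x+je_3}\beta_{x+(j+1)e_3}.
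\]
By Lemma \ref{Wick} with no marked sites, $M$ tends to $\langle\mu_0\mu_{Je_3}\rangle^{n/2}$ as the pairs are separated. Without marked sites, the two-fermion function with fixed fermion $\alpha_0$ has $\hat\alpha^\up-\hat\alpha^\dn=2$ and $\hat\beta^\up=\hat\beta^\dn$. By \eqref{modes}, $\hat\alpha^\up=1$ and $\hat\beta=-\Pi_+/(\zeta\Pi_-)$. So distinct $\alpha$'s in a row have no contraction, and $\langle\mu_0\mu_{Je_3}\rangle$ is the $J\times J$ Toeplitz determinant with symbol $\Pi_+/\Pi_-$. The strong Szeg\H o theorem gives
\[
 M_\infty^{2/n}=\exp\Big(-\sum_{k\ge1}\frac{v^{2k}\cos^2k\gamma}{k}\Big)=(1-v^2)^{1/2}\,|1-v^2e^{2i\gamma}|^{1/2}=2e_3\sqrt m\,\big(1+O(m)\big).
\]

Insert this and \eqref{step2} into \eqref{step1}. The Pfaffian is $O(e^{-cmd})$ by \eqref{pairs}, and $me^{-cmd}=O(\epsilon)$. So the factor $1+O(m)$ is absorbed in the error, and \eqref{result} follows.
\end{proof}

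\subsection{The two-point correlation and the staggered susceptibility}

We finish with the case $n=2$. By \eqref{Fpm} the function $F=F_+F_-$ is
\[
 F(r)=\tfrac12\sinh\psi(r)\,\exp\Big(\tfrac12\int_r^\infty\big(\sinh^2\psi-\psi'^2\big)\,t\,dt\Big).
\]

\begin{corollary}\label{twopoint}
Uniformly in $0<m\le m_0$, in the angles $\gamma_j\ge\gamma_*$ and in the site $x\ne0$,
\[
 \langle\sigma_0\sigma_x\rangle=2\sqrt m\,F(m|x|)\cos Q\cdot x+O\big(|x|^{-1}(1+m|x|)^{-N}\big).
\]
\end{corollary}

\begin{proof}
For $|x|\ge d_0$ use Theorem \ref{main}, (c), and the bound $F_-(r)^2\le C(1+r^{-1/2})$ which follows from \eqref{Tracy}. For $|x|<d_0$ both sides are bounded.
\end{proof}

On the axis $x=Re_3$ this gives the double scaling limit of the Garnier $\tau$-function of \cite{Wit}, as its four singularities collide in pairs on the unit circle. It is the product of the two Painlev\'e III functions in \eqref{Fpm}.

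By \eqref{Tracy}, the main term tends to $2^{2/3}e^{6\zeta'(-1)}|x|^{-1/2}\cos Q\cdot x$ as $m\to0$. In the isotropic model $|x|=\sqrt3R/2$, and we recover Stephenson's constant $0.632226$. This is an independent check on the normalisations. For large $m|x|$ the main term is asymptotic to $\sqrt{2/\pi}\,|x|^{-1/2}e^{-m|x|}\cos Q\cdot x$. The two amplitudes are $0.588\ldots$ and $0.797\ldots$, so the familiar form $|x|^{-1/2}e^{-m|x|}$ with a constant amplitude cannot describe the crossover.

\begin{corollary}\label{suscept}
Let $\chi(q)=\sum_xe^{-iq\cdot x}\langle\sigma_0\sigma_x\rangle$. For fixed angles and $k\in\mathbb R^2$,
\[
 \lim_{m\to0}m^{3/2}\chi(Q+mk)=\frac{2\pi}{\sin\gamma_1\sin\gamma_2\sin\gamma_3}\int_0^\infty F(r)J_0(|k|r)\,r\,dr .
\]
In particular, for the isotropic model with coupling $K\to-\infty$,
\[
 \chi(Q)\sim2\pi\,3^{-3/4}\,e^{3|K|}\int_0^\infty F_+(r)F_-(r)\,r\,dr .
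\]
\end{corollary}

\begin{proof}
The errors in Corollary \ref{twopoint} sum to $O(m^{-1})$. The main term gives two Riemann sums of mesh $m$, with one site per area $he_3$. They are controlled by the bound $F(r)\le Cr^{-1/2}e^{-r}$. One of them converges to the stated integral. The other contains the factor $e^{-2iQ\cdot x}$ and tends to zero, because $2Q$ is not a reciprocal lattice vector. In the isotropic model $m=4e^{2K}/\sqrt3$.
\end{proof}

\begin{remark}
For an even subset $I$ of the points put $\tau_I=\tau\Pf[\rho_{kl}]_{k,l\in I}$. This is the ferromagnetic scaling function with disorder variables at $I$ and spins elsewhere \cite{SMJ}. Expanding the cosines in \eqref{result} gives
\[
 \tau^2\Pf\big[\rho_{kl}\cos Q\cdot(x_k-x_l)\big]=\sum_I\pm\,\tau_I\tau_{I^c}\prod_{k\in I}\cos Q\cdot x_k\prod_{k\notin I}\sin Q\cdot x_k ,
\]
where $\pm$ is the sign of the permutation $(I,I^c)$. In this sense the frustrated spin is $(4m)^{1/4}(\mu\sigma'\cos Q\cdot x+\sigma\mu'\sin Q\cdot x)$, where $(\sigma,\mu)$ and $(\sigma',\mu')$ belong to two massive Ising theories. The limit is unchanged when one constant is added to all the phases $Q\cdot x_k$. So the order parameter acquires a continuous $O(2)$ symmetry, at all scales, which the lattice model does not possess.
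\end{remark}

\begin{remark}
The estimates are not uniform as the triangle \eqref{param} degenerates. That limit leads to the N\'eel and disorder surfaces of \cite{Ste4,Wit}, where the two Dirac points merge, and we do not treat it. Nor do we claim that the exponent $\frac12$ in the error term of \eqref{result} is optimal.
\end{remark}

\end{document}
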